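\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Multisections and a Riemann--Roch theorem]{Multisections and a Riemann--Roch theorem for symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A minimal symplectic 4-manifold has Kodaira dimension $\kappa=0$ exactly when its canonical class is torsion. By the theorems of Morgan and Szab\'o \cite{MS}, Li \cite{L} and Bauer \cite{B}, such a manifold has the rational homology of the K3 surface, the Enriques surface or a torus bundle over the torus. It is conjectured to be diffeomorphic to one of them.

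All these models are fibred by tori, and Li proposed in \cite{L2} to approach the conjecture by finding such tori. This has been carried out in \cite{O} for manifolds with a hypersymplectic triple. With only one symplectic form, the first difficulty is to find curves of small genus. When $b^+=1$, Seiberg--Witten wall crossing and Taubes' theorem \cite{T} take the place of the Riemann--Roch theorem (see \cite{LL}). When $b^+>1$ and $\kappa=0$, the Gromov--Taubes invariants of all nonzero classes vanish. There remain Donaldson's surfaces \cite{D1}, whose genus is quadratic in their area.

In this paper we prove an existence theorem of Riemann--Roch type for every value of $b^+$. Let $(M,\omega)$ be a closed connected symplectic 4-manifold. We identify homology with cohomology and fix an orthogonal splitting
$$H^2(M;\R)=H^+\oplus H^-,\qquad [\omega]\in H^+,$$
into a positive and a negative definite subspace. Thus $A^2=|A^+|^2-|A^-|^2$. By a $J$-curve we mean a finite sum of closed irreducible $J$-holomorphic curves with positive integer multiplicities.

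\begin{theorem}\label{main}
Suppose $[\omega]$ is rational. There are an almost complex structure $J$ tamed by $\omega$ and a constant $C>0$ with the following property. Let $\xi\in H^-$, an integer $k\geq 0$ and a real number $\rho>0$ satisfy
\begin{equation}\label{range}
\rho^2-|\xi|^2\geq 2k+C\rho.
\end{equation}
Then through any $k$ points of $M$ there is a $J$-curve whose class $A$ satisfies
\begin{enumerate}
\item $|A^--\xi|\leq C$,
\item $\big||A^+|-\rho\big|\leq C$,
\item $[\omega]\cdot A\geq \rho/C$.
\end{enumerate}
If $M$ is minimal, $A$ is also represented by an embedded symplectic surface.
\end{theorem}

So the negative part of the class and the length of its positive part can be prescribed up to a bounded error. The number of point conditions is $A^2/2$ up to a linear error, as on an algebraic surface. What is not prescribed is the direction of $A^+$. This is to be expected, since on a K\"ahler surface the class of a curve has to be of type $(1,1)$.

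The theorem reaches classes at bounded distance from the null cone, and this gives surfaces of small genus.

\begin{corollary}\label{cy}
A minimal symplectic 4-manifold with $\kappa=0$ and rational symplectic class contains connected embedded symplectic surfaces $S_n$ with
$$\operatorname{area}(S_n)\to\infty,\qquad \operatorname{genus}(S_n)\leq C\cdot\operatorname{area}(S_n).$$
\end{corollary}

At the other extreme, $\xi=0$, we obtain the following.

\begin{corollary}\label{points}
For $(M,\omega,J)$ as in Theorem \ref{main}, any $k$ points lie on a $J$-curve of area at most $\sqrt{2k\,[\omega]^2}+C$.
\end{corollary}

These results fall short of the classification conjecture. We bring the genus down from quadratic to linear, but we do not produce tori.

The proof uses no gauge theory. Following Donaldson and Smith \cite{DS}, Smith \cite{S3} and Usher \cite{U}, we regard a curve as a family of divisors on the fibres of a Lefschetz pencil. The equation for the underlying family of line bundles has an obstruction in a space of dimension $b^+-1$. The known way to remove it is to vary the symplectic form or the almost complex structure in a family of this dimension (\cite{LL2}, \cite{Lee}). For a general $M$ no suitable family is known.

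We keep $J$ fixed and vary the homology class instead. In Section \ref{multi} we make $J$ admit finitely many curves $V_i$ which span the homology. We then work in one very large class, and impose point conditions which force a curve to contain each $V_i$ at least $m_i$ times. These conditions can be made to depend continuously on \emph{real} numbers $m_i$, at the cost of a linear number of extra conditions. The residual class can then be moved over a disc of dimension $b^+-1$, on whose boundary the obstruction has degree $\pm1$. The equations are set up in Section \ref{equations}. A zero of the obstruction is found in Section \ref{vanishing}, by a $U(1)$-equivariant finite dimensional approximation in the spirit of \cite{BF}.

\section{Positive multisections}\label{multi}

By \cite{D2}, for suitable large $N$ there is a Lefschetz pencil on $M$ with symplectic fibres dual to $N[\omega]$. We may assume that the fibres have genus $g\geq2$ and are all irreducible \cite{S2}. The pencil map is holomorphic for an almost complex structure $J_0$ tamed by $\omega$. Near the base points and the critical points $J_0$ is integrable, and the map is $[\zeta_1:\zeta_2]$ and $\zeta_1\zeta_2$ respectively.

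Blowing up the base points gives a Lefschetz fibration $f:X\to S^2$, with fibres $\Sigma_z$ and exceptional sections $E_j$. Put $E=\bigcup E_j$. We regard $H^2(M)$ as a subspace of $H^2(X)$, so that the fibre class is $F=N[\omega]-\sum E_j$.

\begin{definition}
An almost complex structure $J$ on $X$ is \emph{fibred} if $f$ is $J$-holomorphic, $J=J_0$ near the critical points, and $J$ agrees with $J_0$ to infinite order along $E$.
\end{definition}

The next lemma is the argument of Thurston \cite{Th} and Gompf \cite{G}.

\begin{lemma}\label{tame}
A fibred $J$ descends to a smooth almost complex structure on $M$, tamed by a symplectic form isotopic to $\omega$.
\end{lemma}

\begin{proof}
It descends because $J-J_0$ is flat along $E$. Let $\sigma$ be the Fubini--Study form of area $1$. The form $f^*\sigma$ is positive on non-vertical complex lines and zero on vertical ones. The form $\omega$ is positive on vertical lines, and tames $J$ near the base points and the critical points. Hence $\omega+tf^*\sigma$ tames $J$ off the base points for some large $t$.

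Near a base point $f^*\sigma$ is a positive multiple of $dd^c\log|\zeta|^2$. In the ball of radius $\epsilon$, replace the potential by a smooth plurisubharmonic function with second derivatives $O(\epsilon^{-2})$. We get a smooth closed form $\beta$ in the class $N[\omega]$. As $J-J_0=O(\epsilon^3)$ in the ball, $\omega+t\beta$ tames $J$ when $\epsilon$ is small. The forms $(\omega+\tau\beta)/(1+\tau N)$, $0\leq\tau\leq t$, are cohomologous and tame $J_0$, so Moser's theorem applies.
\end{proof}

Away from the critical points we use coordinates $(z,w)$, where $z$ is a holomorphic coordinate on $S^2$ and $w$ is holomorphic along the fibres. A graph $w(z)$ is $J$-holomorphic exactly when
\begin{equation}\label{graph}
w_{\bar z}=u(z,w)
\end{equation}
for a smooth function $u$ determined by $J$. Let $W$ be a section of $f^*\Lambda^{0,1}\otimes T^{\rm vert}X$ which vanishes near the critical points and to infinite order along $E$. Adding $W$ to $u\,d\bar z\otimes\partial_w$ gives another fibred structure, equal to $J$ on the fibres. We denote it by $J+W$.

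\begin{proposition}\label{span}
There are
\begin{itemize}
\item a union $\Delta$ of disjoint closed discs about the critical values, and a closed disc $\Delta_0$ disjoint from $\Delta$,
\item a fibred structure $J_1$, integrable over $\Delta\cup\Delta_0$,
\item integral classes $e_1,\dots,e_l$ spanning $H^2(X;\R)/\R F$, with $e_i\cdot F\geq 2g+1$ and $e_1-e_2\in\R F$,
\item a constant $w_0$,
\end{itemize}
such that the following holds for all positive integers $n_1,\dots,n_l$. There is $W$ with $|W|\leq w_0$, vanishing near $E$ and over $\Delta\cup\Delta_0$, and there are distinct irreducible $(J_1+W)$-curves $V_i$ in the classes $e_i+n_iF$. Over the complement of $\Delta_0$, the union $V=\bigcup V_i$ is an unramified cover which misses $E$ and the critical points.
\end{proposition}

The point of the proposition is that $w_0$ does not depend on the $n_i$.

\begin{proof}
{\bf Step 1}. Choose a fibred structure which is integrable near the singular fibres. Choose integral classes $e_i$ with the listed properties; we will change them only by multiples of $F$. Put $r_i=e_i\cdot F$.

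Give a line bundle with Chern class $e_i$ a holomorphic structure along the fibres, coming from a holomorphic structure near the singular fibres. The spaces of fibrewise holomorphic sections form a vector bundle of rank at least $3$ over $S^2$. Call an $l$-tuple of divisors on $\Sigma_z$ \emph{good} if they are reduced, disjoint, and miss $E$ and the node. Since $r_i\geq 2g+1$, the tuples of sections with good divisors form a nonempty connected open set in each fibre. So we can choose nowhere zero smooth sections of the $l$ vector bundles which are good over a tree containing the critical values. They are then good outside the interior of a closed disc $\Delta_0'$ of regular values.

After a small perturbation the sheets of these divisors are holomorphic near small discs $\Delta$ about the critical values. Change the fibred structure near $\Delta_0'$ so that over $\Delta_0'$ it is a holomorphic product $\Delta_0'\times\Sigma$ in which the $E_j$ are constant. This is $J_1$.

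{\bf Step 2}. Let $\mathcal U\subset\prod \mathrm{Sym}^{r_i}\Sigma$ be the set of good tuples. Over $\partial\Delta_0'$ our divisors form a loop in $\mathcal U$ which is contractible in $\prod\mathrm{Sym}^{r_i}\Sigma$. The Abel--Jacobi map $\mathcal U\to\prod\mathrm{Pic}^{r_i}\Sigma$ is smooth and surjective with connected fibres. For such a morphism, the fundamental group of a general fibre maps onto the kernel of the induced map on $\pi_1$ \cite[Lemma 1.5]{N}. Hence, over a collar of $\partial \Delta_0'$, we can deform the loop within $\mathcal U$ until the $i$-th divisor moves in a fixed linear system $|L_i|$.

Lift this loop to $H^0(L_i)\setminus 0$, approximate it by a Laurent polynomial in $z$, and multiply by a power of $z$. We obtain a polynomial $s_i(z)$ with values in $H^0(L_i)$. Take general $t_i\in H^0(L_i)$ and small $\epsilon\neq0$, and define $V_i$ over the inner disc by
\begin{equation}\label{fill}
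z^{n_i}s_i(z)+\epsilon t_i=0.
\end{equation}
On a thin annulus these divisors are close to those of the loop, so we can interpolate within $\mathcal U$. Let $\Delta_0$ be a disc bounded by a circle in this annulus, on the inner side of the interpolation.

As $H_2(\Delta_0'\times\Sigma)$ is generated by $F$, the class of $V_i$ is $e_i+n_iF$ after a change of $e_i$ which is independent of $n_i$.

{\bf Step 3}. For general $t_i$ the curve (\ref{fill}) contains no fibre. Write $z^{n_i}s_i(z)=z^d(s^0+O(z))$ with $s^0\neq0$, and put $z=\epsilon^{1/d}\zeta$. As $\epsilon\to0$ the curve converges on compact sets to $\{\zeta^ds^0+t_i=0\}$. This limit is smooth and connected, because $t_i$ has simple zeros, none shared with $s^0$. So for small $\epsilon$ all $r_i$ sheets lie in one component, and $V_i$ is irreducible.

Outside $\Delta_0$ the surface $V$ is embedded and transverse to the fibres, and we choose $W$ to make its tangent planes complex. As $\epsilon\to0$, this part of $V$ converges smoothly to a surface independent of the $n_i$. Taking $\epsilon$ small in terms of the $n_i$, we get a uniform bound on $W$.
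\end{proof}

\section{The equations for a family of divisors}\label{equations}

In this section $W$ and $V$ are as in Proposition \ref{span}, and
\begin{equation}\label{J}
J=J_1+W+W'.
\end{equation}
Here $W'$ is any section with $|W'|\leq 1$ which vanishes to infinite order along $V\cup E\cup f^{-1}(\Delta)$. For $p\in\R^l$ we write $pV=\sum p_iV_i$.

\subsection{The obstruction space}

Let $R\to S^2$ be the dual of the Hodge bundle, with fibres $H^0(\Sigma_z,K_{\Sigma_z})^*\cong H^1(\Sigma_z,\Oh)$. Over the regular values, integration identifies $R_z$ with $H_1(\Sigma_z;\R)$, so $R$ has a flat real connection $d$. Set
$$\D a=(da)^{0,1}.$$
Over $\Delta$ the fibration is holomorphic, flat sections are holomorphic, and $\D$ is the usual $\bar\partial$ operator. Hence $\D$ extends to a real linear Cauchy--Riemann operator on all of $S^2$. It depends only on $J_1$.

\begin{lemma}\label{coker}
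The kernel of the adjoint of $\D$ is naturally identified with a positive definite subspace $P\subset F^\perp\subset H^2(X;\R)$ of dimension $b^+-1$.
\end{lemma}

\begin{proof}
An element of this kernel is a $(1,0)$-form $\theta$ with values in $R^*$ such that $\mathrm{Re}\int\langle\theta\wedge da\rangle=0$ for all $a$. Over $\Delta$ it is holomorphic, and defines a holomorphic 2-form on $f^{-1}(\Delta)$. Over the regular values, $\mathrm{Re}\,\theta$ is a closed 1-form with values in the local system $H^1(\Sigma_z;\R)$.

Choose a 2-form $\Omega_0$ on $X$ which restricts to zero on the fibres and on $E_1$, has mixed part $\mathrm{Re}\,\theta$, and near the singular fibres is the real part of the holomorphic 2-form. Then $d\Omega_0$ is the product of $f^*\sigma$ with a fibrewise closed 1-form. This 1-form is fibrewise exact, because $\mathrm{Re}\,\theta$ is closed. Hence $\Omega_\theta=\Omega_0+hf^*\sigma$ is closed for a smooth function $h$ vanishing on $E_1$ and near the singular fibres.

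Locally $\Omega_\theta$ is $\mathrm{Re}(\phi\,dz\wedge dw)$ plus a multiple of $f^*\sigma$, so $\Omega_\theta^2$ is a positive multiple of $|\phi|^2$. Thus $\theta\mapsto[\Omega_\theta]$ is injective, and its image $P\subset F^\perp$ is positive definite. As $F^2=0$ and $F\neq0$, we have $\dim P\leq b^+-1$.

For the opposite inequality, let $\chi_h=(1-b_1+b^+)/2$. By the signature formula of \cite{S1} the Hodge bundle has degree $\chi_h+g-1$. So $\D$ has real index $2-2\chi_h=1+b_1-b^+$. Restriction to the fibres embeds $H^1(X;\R)$ in $\ker\D$. Therefore the cokernel has dimension at least $b^+-1$.
\end{proof}

Define linear maps to $P^*$ by
$$\Pi(\eta)(\Omega_\theta)=\mathrm{Re}\int_{S^2}\langle\theta\wedge\eta\rangle,\qquad \Phi(e)(\Omega_\theta)=[\Omega_\theta]\cdot e,$$
for $\eta\in L^4(\Lambda^{0,1}\otimes R)$ and $e\in H^2(X;\R)$. The image of $\D$ is the kernel of $\Pi$. Fix a bounded linear map $G:L^4\to W^{1,4}$ such that $\D G\eta-\eta$ is a smooth form depending linearly on $\Pi(\eta)$. In particular $\D G\eta=\eta$ when $\Pi(\eta)=0$.

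A local section $x(z)$ of $f$ has an Abel--Jacobi image $I(z)=\int_{E_1(z)}^{x(z)}\in R_z$, defined up to a flat section. Since $I$ is holomorphic in $x$ along the fibres, $\D I$ takes the same value on all sections which have a $J$-complex tangent plane at a given point $x$. Call this value $\mu(x)$. It vanishes over $\Delta$, and is affine in $W+W'$. Thus $\mu$ is continuous on $X$, with a bound independent of the $n_i$.

We extend $\mu$ linearly to divisors on the fibres. There is then a constant $C_0$, \emph{independent of the $n_i$ and of $W'$}, such that
\begin{equation}\label{bound}
|\Pi(\mu(Z))|\leq C_0\,d
\end{equation}
for every measurable family $Z=\{Z_z\}$ of effective real divisors of degree at most $d$.

\begin{lemma}\label{period}
Up to a universal sign, which we absorb in $\Phi$, we have $\Pi(\mu(V_i))=\Phi(V_i)$.
\end{lemma}

\begin{proof}
Let $x(z)$ be a local sheet of $V_i$ over regular values. Integrating $\Omega_\theta$ along paths in the fibres from $E_1(z)$ to $x(z)$ gives the 1-form $\pm\mathrm{Re}\langle\theta,I\rangle$. By Stokes' theorem its derivative is $\pm x^*\Omega_\theta$, as $\Omega_\theta$ vanishes on $E_1$. Since $\mathrm{Re}\,\theta$ is closed and $\theta$ has type $(1,0)$, we also have
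$$d\,\mathrm{Re}\langle\theta,I\rangle=-\mathrm{Re}\langle\theta\wedge \D I\rangle=-\mathrm{Re}\langle\theta\wedge\mu(x)\rangle.$$
Now sum over the sheets and integrate.
\end{proof}

\subsection{Linear systems}

Let $D=d\sum V_i$ for a positive integer $d$, and let $L=\Oh(D)$. This line bundle is holomorphic along the fibres, and over $\Delta$.

Represent the elements $a\in R_z$ by $(0,1)$-forms on $\Sigma_z$ supported away from $V$ and the node. We do this smoothly in $z$ and linearly in $a$, using $\bar\partial$-closed forms on $X$ near the singular fibres. Adding these forms to the $\bar\partial$ operator of $L$, with the normalization of Abel's theorem, gives line bundles $L_a$ on $\Sigma_z$. \emph{Near $V$ they are all equal to $L$.} The spaces $H^0(\Sigma_z,L_a)$ form a vector bundle $\E$ over the total space of $R$. It is holomorphic along the fibres of $R$, and near the critical values. We give it a Hermitian metric.

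\begin{lemma}\label{index}
A complex Cauchy--Riemann operator on the restriction $\E_0$ of $\E$ to the zero section has index $\chi=D^2/2+O(d)$.
\end{lemma}

\begin{proof}
Build $D$ by adding one curve at a time, starting from $V_1$. When $D'$ is replaced by $D'+V_i$, the quotient of the two bundles of sections has fibres $H^0(\Oh(D'+V_i)|_{V_i\cap\Sigma_z})$. The degree of such a bundle depends only on the degree of the line bundle on the irreducible curve $V_i$, and rises by one when we twist by a general point. So the index grows by $(D'+V_i)\cdot V_i+O(1)$, while $D'^2/2$ grows by $D'\cdot V_i+O(1)$.
\end{proof}

{\bf The vector field $\nu$}. Use local coordinates $(z,a,s)$ on $\E$ which are holomorphic for fixed $z$. Over a regular value, $(a,[s])\mapsto\dv s$ is a local biholomorphism onto a symmetric product of $\Sigma_z$. The power sums of the clusters $w_1,\dots,w_n$ of zeros of $s$ are therefore coordinates. In view of (\ref{graph}), we define
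$$\nu=\partial_{\bar z}+\nu'\partial_a+\nu''\partial_s\qquad\text{by}\qquad
\nu\Big(\sum_h w_h^j\Big)=\sum_h jw_h^{j-1}u(z,w_h).$$
This is the almost complex structure induced by $J$, as in \cite{U}. Near the critical values we take $\nu=\partial_{\bar z}$ in holomorphic coordinates, which agrees with the above.

The component $\nu''$ is defined modulo $s$. The field $\nu$ is continuous on $s\neq0$ and invariant under scaling of $s$. By Abel's theorem, for a section $a$ of $R$,
\begin{equation}\label{abel}
(a_{\bar z}-\nu')\,d\bar z=\D a-\mu(\dv s)+\mu(D).
\end{equation}

Near a point of $V$, write $s(w)$ as a unit times $Q(w)=\prod(w-w_h)$. Then
$$(\nu+u\partial_w)Q=Q\sum_h\frac{u(z,w)-u(z,w_h)}{w-w_h}.$$
Since $u$ is Lipschitz, we have, locally uniformly,
\begin{equation}\label{lip}
|(\nu+u\partial_w)(s(w))|\leq \mathrm{const}\cdot|s(w)|.
\end{equation}

{\bf The equation for $s$}. Let $\nabla$ be a connection on $\E$ which is compatible with the holomorphic structure along the fibres of $R$. Let $\Gamma\,da$ be its local connection form along these fibres. For a section $a$ of $R$ and a section $s$ of $a^*\E$, consider the condition
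\begin{equation}\label{local}
s_{\bar z}+\Gamma(a_{\bar z}-\nu')s\equiv\nu''\pmod s .
\end{equation}
It prescribes $(a^*\nabla)^{0,1}s$ modulo $s$ as a function of $(z,a,s)$. Taking the representative orthogonal to $s$, we get an equation
\begin{equation}\label{seq}
(a^*\nabla)^{0,1}s=b(a,s).
\end{equation}
Here $b$ is continuous and $b(a,\lambda s)=\lambda b(a,s)$ for $\lambda\in\C$. We consider solutions of class $W^{1,4}$.

\begin{lemma}\label{curve}
Suppose $(a,s)$ solves (\ref{seq}) with $s\not\equiv0$. Then $s$ vanishes at finitely many points of $S^2$. If in addition $\D a=\mu(\dv s)-\mu(D)$, then the zero divisor of $s$ in $X$ is a $J$-curve in the class $D$.
\end{lemma}

\begin{proof}
By the Carleman similarity principle \cite[Section 2.3]{McS}, near each point $s=(z-z_0)^ns'$, with $n\geq0$ and $s'$ nonvanishing of class $W^{1,4}$. The first factor contributes $n$ copies of a fibre. By (\ref{abel}) and (\ref{local}), the divisor of $s'$ is tangent to $\nu$. Near a critical value it is therefore an analytic set.

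Near a regular value, consider one cluster of zeros over a small disc. Let $O$ be the open set where the number of distinct zeros is largest. Over $O$ the distinct zeros $w_h$ are locally $W^{1,4}$ functions satisfying (\ref{graph}). The product $q=\prod_{h\neq h'}(w_h-w_{h'})$, extended by zero, is continuous, and $|q_{\bar z}|\leq\mathrm{const}\cdot|q|$ on $O$. So $q=e^vq_0$ with $v$ continuous and $q_0$ holomorphic off its zero set. By Rad\'o's theorem $q_0$ is holomorphic, and the complement of $O$ is discrete.

At a point $z_0$ of this complement, each branch is a continuous function of $t$, where $z-z_0=t^r$. It is $J$-holomorphic for $t\neq0$, and hence at $t=0$. So the zero divisor is a $J$-curve, and its class is $c_1(L)=D$.
\end{proof}

Let $p\in{\mathbb Z}_{\geq0}^l$. Restriction to the finite scheme $pV\cap\Sigma_z$ maps $\E$ to a bundle which is pulled back from $S^2$, since $L_a=L$ near $V$.

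\begin{definition}
The connection $\nabla$ is \emph{$p$-adapted} if this restriction map is parallel along the fibres of $R$.
\end{definition}

If $(D-pV)\cdot F\geq 2g-1$ the restriction map is onto, and a smooth splitting provides a $p$-adapted connection. The $p$-adapted connections form a convex set, and they are $p'$-adapted for $p'\leq p$.

The next lemma says that B\'ezout's theorem for the curves $V_i$ holds for all solutions of (\ref{seq}), whether or not they define $J$-curves.

\begin{lemma}\label{bezout}
Let $\nabla$ be $\bar p$-adapted, and let $(a,s)$ solve (\ref{seq}) with $\D a$ bounded. Let $p\leq\bar p$ with $p_i<\bar p_i$, and suppose that $s$ vanishes on $pV$ in every fibre. Let $\sigma_p$ be the defining section of $\Oh(pV)$. If $s/\sigma_p$ has more than $(D-pV)\cdot V_i$ zeros on $V_i$, then $s$ vanishes on $pV+V_i$ in every fibre.
\end{lemma}

\begin{proof}
Regard $s$ as a function of $(z,w)$ near $V$, and put $T=\partial_{\bar z}+u\partial_w$. By (\ref{local}), the $\bar z$-derivative of $(a,s)$ is the sum of three terms: $\nu$, a bounded multiple of $s$, and the $\nabla$-horizontal lift of $a_{\bar z}-\nu'$. The last term does not change the restriction of $s$ to $\bar pV$. So (\ref{lip}) gives
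$$Ts=\psi s+\tau,$$
where $\psi$ is bounded, and $\tau$ is holomorphic in $w$ and vanishes on $\bar pV$. Since $V$ is $J$-holomorphic, the computation leading to (\ref{lip}) also gives $T\sigma_p=\psi'\sigma_p$ with $\psi'$ bounded. Thus $s'=s/\sigma_p$ satisfies
$$Ts'=(\psi-\psi')s'+\tau/\sigma_p$$
off $V$. For almost every $z$, the function $Ts'$ is continuous in $w$ and $\tau/\sigma_p$ vanishes on $V_i$. Hence $|Ts'|\leq\mathrm{const}\cdot|s'|$ on $V_i$.

By (\ref{graph}), $Ts'$ is the $\bar z$-derivative of $s'$ along $V_i$. So on the normalization of $V_i$, which is connected, $s'$ is a $W^{1,4}$ section with $|\bar\partial s'|\leq\mathrm{const}\cdot|s'|$ of a line bundle of degree $(D-pV)\cdot V_i$. By the similarity principle, either it vanishes identically or all its zeros are isolated and positive. The hypothesis excludes the second case.
\end{proof}

\subsection{Finite dimensional approximations}

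We will need a Borsuk--Ulam theorem with parameters. Let $Y$ be a closed ball in $\R^q$, and $B$ a closed ball about $0$ in a real Banach space. Let $\Lambda:H\to H'$ be a complex Fredholm operator of positive index, and let $S$ be the unit sphere of $H$.

\begin{lemma}\label{BU}
Let $\alpha$, $K$, $c$ be continuous maps from $Y\times B\times S$ to $B$, $H'$, $\R^q$, with relatively compact images. Assume that $\alpha$ and $c$ are $U(1)$-invariant and that $K$ is $U(1)$-equivariant. Put
$$\mathcal Z=\{(y,a,s)\mid a=\alpha(y,a,s),\ \Lambda s=K(y,a,s)\}.$$
If $q>0$, suppose there is a map $\gamma:\partial Y\to\R^q\setminus0$ of nonzero degree with $|c-\gamma(y)|<|\gamma(y)|$ at all points of $\mathcal Z$ over $\partial Y$. Then $c$ vanishes at some point of $\mathcal Z$.
\end{lemma}

\begin{proof}
Any sequence along which $a-\alpha$ and $\Lambda s-K$ tend to zero has a subsequence converging to a point of $\mathcal Z$. So it suffices to find solutions after replacing $\alpha$ and $K$ by arbitrarily good uniform approximations, and the boundary hypothesis persists for these.

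Using Schauder projections and averaging over $U(1)$, we may assume the following. The map $\alpha$ takes values in the interior of $B_U=B\cap U$, for a finite dimensional subspace $U$. The map $K$ takes values in a complex subspace $H_0'$ of finite dimension $n$, with $H_0'+\mathrm{im}\,\Lambda=H'$. Then $H_0=\Lambda^{-1}(H_0')$ has dimension at least $n+1$.

The triple $(c,a-\alpha,\Lambda s-K)$ is a section of $\R^q\oplus U\oplus\Oh(1)^n$ over $Y\times B_U\times{\mathbb P}(H_0)$, with no zeros on the boundary. Deform $c$ linearly to an extension of $\gamma$, and then deform $\alpha$ linearly to $0$. No zeros appear on the boundary. Hence the relative Euler class is the product of $\deg\gamma$ (read as $1$ if $q=0$), a generator of the top relative cohomology of $Y\times B_U$, and $c_1(\Oh(1))^n$. This is nonzero, so the section has a zero.
\end{proof}

\section{Vanishing of the obstruction}\label{vanishing}

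In this section we find the curves on $X$. We begin by choosing the integers $n_i$.

Let $\hat\omega$ be the unit vector in the direction of $[\omega]$, and write $H^+=\R\hat\omega\oplus H^+_0$ orthogonally. The space $H_0^+\oplus H^-$ lies in $F^\perp$ and does not contain $F$. By Lemma \ref{coker}, $P$ maps to a maximal positive subspace of $F^\perp/\R F$. So $\Phi(e)\neq0$ for every nonzero $e\in H_0^+\oplus H^-$ with $e^2\geq0$. In particular $\Phi:H_0^+\to P^*$ is an isomorphism. By compactness there are $c_0>0$ and $\delta\in(0,1)$ such that
\begin{equation}\label{lower}
|\Phi(t\hat\omega+y+\eta)|\geq c_0>C_0\,\delta\,F\cdot\hat\omega
\end{equation}
whenever $0\leq t\leq\delta$, $y\in H_0^+$, $|y|^2=1-\delta^2$, and $\eta\in H^-$, $|\eta|\leq1$.

Let $Y$ be the ball $|y|^2\leq1-\delta^2$ in $H_0^+$. For $\xi\in H^-$ with $|\xi|\leq\rho$ and $y\in Y$, put
$$A_y=\rho\sqrt{1-|y|^2}\,\hat\omega+\rho y+\xi.$$
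Then $A_y^2=\rho^2-|\xi|^2$, and $F\cdot A_y\geq\delta\rho\,F\cdot\hat\omega$ with equality on $\partial Y$.

Since $C_0$, and hence $\delta$, does not depend on the $n_i$, we can now fix the $n_i$ so large that
\begin{equation}\label{nef}
V_i\cdot V_j>0,\qquad A_y\cdot V_i\geq0
\end{equation}
for all $i,j$ and all such $\rho,\xi,y$. We also arrange that $V_1$ and $V_2$ have different classes. Then the $V_i$ span $H^2(X;\R)$. From now on, constants may depend on $V$, but not on $\rho$, $\xi$, $k$ or $y$.

\begin{theorem}\label{exist}
There is a constant $C$ with the following property. Let $J$ be as in (\ref{J}), let $\xi,k,\rho$ satisfy (\ref{range}), and let $x_1,\dots,x_k\in X\setminus V$. Then there is a $J$-curve in $X$ through these points whose class is within distance $C$ of $A_y$, for some $y\in Y$.
\end{theorem}

\begin{proof}
Note that (\ref{range}) implies $\rho\geq C$ and $\rho\geq|\xi|$. Fix a linear right inverse of the map $p\mapsto pV$. For an integer $d$ equal to a large fixed multiple of $\rho$, rounded up, we can then write
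$$D=d\sum V_i=A_y+m(y)V,$$
where $m:Y\to\R^l$ is continuous and $\rho\leq m_i(y)\leq2d$. We use the bundle $\E$ attached to this $D$.

{\bf Step 1. The connections}. If $C$ is large, then
$$\Big(D-\sum(\lceil m_i(y)\rceil+1)V_i\Big)\cdot F\geq F\cdot A_y-2\sum V_i\cdot F\geq2g-1.$$
So near each point of $Y$ there is a single connection which is $\lceil m(y)\rceil$-adapted for all nearby $y$. A partition of unity on $Y$ gives a continuous family $\nabla^y$ of $\lceil m(y)\rceil$-adapted connections. Let $b^y$ be the corresponding terms in (\ref{seq}).

{\bf Step 2. The linear conditions}. For integers $0\leq j\leq 2d$ put
$$n_{ij}(y)=\Big(D-\frac{j}{m_i(y)}\,m(y)V\Big)\cdot V_i.$$
For $j\leq m_i(y)$ this is a convex combination of $D\cdot V_i$ and $A_y\cdot V_i$, so it is nonnegative by (\ref{nef}). Let $C_1=\max_i\sum_{i'}V_{i'}\cdot V_i$. For integers $h\geq1$ define continuous weights
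$$\lambda_{ijh}(y)=\max\{0,\,m_i(y)-j\}\cdot\max\{0,\,n_{ij}(y)+C_1+2-h\}.$$
Only finitely many of them are not identically zero. At each $y$, the number of positive weights is at most
$$\sum_i\sum_{j<m_i}(n_{ij}+C_1+2)=\sum_i m_i\,\frac{D+A_y}{2}\cdot V_i+O(\rho)=\frac{D^2-A_y^2}{2}+O(\rho).$$
By Lemma \ref{index} and (\ref{range}), if $C$ is large this number is at most
$$r=\chi-1-k.$$

Choose vectors $v_{ijh}\in\C^r$, any $r$ of which are independent. Choose distinct points $x_{ih}\in V_i$ over the complement of $\Delta_0$, with a fibre coordinate $w$ and a trivialization of $L$ near each. Define
$$\ell_y(s)=\Big(s(x_1),\dots,s(x_k),\ \sum_{i,j,h}\lambda_{ijh}(y)\,\partial_w^js(x_{ih})\,v_{ijh}\Big)\in\C^{\chi-1}.$$
This is continuous in $y$. By the choice of the $v_{ijh}$, if $\ell_y(s)=0$ then $\partial_w^js(x_{ih})=0$ whenever $\lambda_{ijh}(y)>0$.

{\bf Step 3. Divisibility}. Suppose $(a,s)$ solves (\ref{seq}) for $\nabla^y$, with $\D a$ bounded and $\ell_y(s)=0$. We claim that
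\begin{equation}\label{divisible}
s\ \text{vanishes on}\ \lceil m(y)\rceil V\ \text{in every fibre.}
\end{equation}
List the pairs $(i,j)$ with $0\leq j<m_i$ in order of increasing $j/m_i$. We split off one copy of $V_i$ for each pair.

When we reach $(i,j)$, the section $s$ is known to vanish on $pV$, where $p_i=j$ and $|p_{i'}-jm_{i'}/m_i|\leq1$ for all $i'$. Hence
$$(D-pV)\cdot V_i\leq n_{ij}+C_1.$$
At $x_{ih}$ the section $\sigma_p$ vanishes to order exactly $j$. So $s/\sigma_p$ vanishes at $x_{ih}$ for all $h<n_{ij}+C_1+2$. These are more than $n_{ij}+C_1$ points, and Lemma \ref{bezout} shows that $s$ vanishes on $pV+V_i$. This proves (\ref{divisible}).

{\bf Step 4. The degree argument}. Let $\varphi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For $\epsilon>0$ define
$$\eta_\epsilon(y,a,s)=\varphi(|s|/\epsilon)\,\mu\big(\dv s-m(y)V\big)-\mu\big(D-m(y)V\big).$$
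This is a continuous form on $S^2$, bounded uniformly in $y,a,s,\epsilon$. It depends continuously on $(a,s)$ in the $C^0$ topology. Consider the system
\begin{equation}\label{system}
a=G\eta_\epsilon,\qquad (a^*\nabla^y)^{0,1}s=b^y(a,s),\qquad\ell_y(s)=0,
\end{equation}
and the obstruction $c=\Pi(\eta_\epsilon)\in P^*$.

We put this in the form of Lemma \ref{BU}. Identify $\E$ smoothly with the pullback of $\E_0$. Let $H=W^{1,4}(\E_0)$, and let
$$\Lambda=(\bar\partial,0):H\to L^4(\Lambda^{0,1}\otimes\E_0)\oplus\C^{\chi-1}$$
for a fixed Cauchy--Riemann operator $\bar\partial$. The index of $\Lambda$ is $1$. Let $\alpha=G\eta_\epsilon$, and let $B$ be a ball in $W^{1,4}(R)$ containing the image of $\alpha$ for all $\epsilon$. Substitute $\alpha$ for $a$ in the last two equations of (\ref{system}). They then take the form $\Lambda s=K(y,a,s)$. The maps $\alpha$, $K$ and $c$ are continuous for the $C^0$ topology on $(a,s)$. Since $W^{1,4}\subset C^0$ is compact, their images are relatively compact. They have the required $U(1)$-symmetry.

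For a solution of (\ref{system}), $\D a$ is bounded. So by (\ref{divisible}) the real divisor $\dv s-m(y)V$ is effective wherever $s(z)\neq0$, and its degree is $F\cdot A_y$. By Lemma \ref{period} and (\ref{bound}),
$$|c+\Phi(A_y)|\leq C_0\,F\cdot A_y.$$
If $y\in\partial Y$, then by (\ref{lower}) the right side is less than $c_0\rho\leq|\Phi(A_y)|$. Also by (\ref{lower}), the map $\gamma(y)=-\Phi(A_y)$ on $\partial Y$ is homotopic in $P^*\setminus0$ to the linear isomorphism $y\mapsto-\rho\Phi(y)$. So it has degree $\pm1$.

Lemma \ref{BU} now gives a solution $(y_\epsilon,a_\epsilon,s_\epsilon)$ of (\ref{system}) with $\|s_\epsilon\|_{W^{1,4}}=1$ and $c=0$. The vanishing of $c$ means that $\D a_\epsilon=\eta_\epsilon$.

{\bf Step 5. The limit}. Let $\epsilon\to0$. A subsequence converges to some $(y,a,s)$, uniformly and weakly in $W^{1,4}$. The equation for $s_\epsilon$ gives $\|s_\epsilon\|_{W^{1,4}}\leq\mathrm{const}\cdot\|s_\epsilon\|_{C^0}$ with a constant independent of $\epsilon$, so $s\not\equiv0$. The limit solves (\ref{seq}), and $\ell_y(s)=0$.

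By Lemma \ref{curve}, $s$ has finitely many zeros in $S^2$. Hence $\varphi(|s_\epsilon|/\epsilon)\to1$ almost everywhere, and
$$\D a=\mu(\dv s)-\mu(D).$$
By Lemma \ref{curve} again, the zero divisor of $s$ is a $J$-curve in the class $D$. It passes through $x_1,\dots,x_k$, and by (\ref{divisible}) it contains $\lceil m(y)\rceil V$. Remove this part. What is left is a $J$-curve through the same points, and its class
$$A_y-(\lceil m(y)\rceil-m(y))V$$
is within a bounded distance of $A_y$.
\end{proof}

\begin{remark}
The term $C\rho$ in (\ref{range}) is what we pay for continuity in $y$. Passing from one multiplicity of $V_i$ to the next takes about $A_y\cdot V_i$ conditions, and these have to be held in reserve. For this reason the method does not reach classes of square zero, even when $\kappa=0$.
\end{remark}

\section{Proof of Theorem \ref{main}}

We first choose the term $W'$ in (\ref{J}).

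\begin{lemma}\label{generic}
Suppose $M$ is minimal. For generic $W'$, every irreducible $J$-curve in $M$ has nonnegative square.
\end{lemma}

\begin{proof}
Let $Z\subset X$ be the proper transform of the curve. The square in $M$ is $Z^2+\sum(Z\cdot E_j)^2$. So we may assume that $Z$ is neither a fibre nor one of the $V_i$. Then $Z$ has an open set of embedded points outside $V\cup E\cup f^{-1}(\Delta)$ at which it is transverse to the fibres.

At these points the variations of $W'$ span the vertical directions, and the variations of the complex structure of the domain span the tangent directions. By the usual transversality argument \cite[Section 3.2]{McS}, all such curves have nonnegative index for generic $W'$. If $Z$ has geometric genus $g_Z$, this says $c_1\cdot Z\geq1-g_Z$. The adjunction formula then gives $Z^2\geq g_Z-1$, with equality only if $Z$ is embedded.

So a curve of negative square in $M$ is an embedded sphere of square $-1$. It is symplectic for the form of Lemma \ref{tame}, contrary to minimality.
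\end{proof}

We can now prove Theorem \ref{main}.

\begin{proof}
Take $J$ as in (\ref{J}), with $W'$ generic. By Lemma \ref{tame} it descends to $M$, and after an isotopy it is tamed by $\omega$.

{\bf Existence of the curve}. Suppose first that the $k$ points avoid the images of $V$ and $E$. Project the curve of Theorem \ref{exist} to $M$. As $A_y\in H^2(M;\R)$, the class $A$ of the projection is within a bounded distance of $A_y$. Since
$$A_y^-=\xi,\qquad|A_y^+|=\rho,\qquad\hat\omega\cdot A_y\geq\delta\rho,$$
the three estimates hold after enlarging $C$. Only finitely many classes satisfy them, so the case of arbitrary points follows by Gromov compactness.

{\bf The embedded surface}. Let $M$ be minimal, and let $\sum p_jZ_j$ be the curve just found. By Lemma \ref{generic}, $Z_j^2\geq0$. Distinct irreducible $J$-curves can be perturbed to immersed symplectic surfaces whose union has only positive transverse double points (see \cite[Section 3]{LU}). Smooth the double points of each $Z_j$. Since $Z_j^2\geq0$, we can then replace $Z_j$ by $p_j$ nearby symplectic copies which meet positively and transversally. Smoothing all remaining double points gives an embedded symplectic surface in the class $A$. Each of its components has nonnegative square.
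\end{proof}

It remains to prove the two corollaries.

\begin{proof}[Proof of Corollary \ref{cy}]
By \cite{L} the signature of $M$ is at most $0$, so $b^-\geq1$. Apply Theorem \ref{main} with $k=0$ and $\rho=|\xi|+C$, and let $|\xi|\to\infty$. We get embedded symplectic surfaces of area at least $\rho/C$, in classes with $A^2=O(\rho)$. As the canonical class is torsion, a component $S$ of such a surface satisfies
$$0\leq2\operatorname{genus}(S)-2=S^2\leq A^2.$$

Suppose no component of any of these surfaces is a torus. Then the components are disjoint and have positive square, so each surface has at most $b^+$ of them. The components of largest area form the required sequence.

If some component is a torus, it has a neighbourhood $T^2\times D^2$. The graph of a small multiple of the $n$-valued function $e^{i\vartheta/n}$, where $\vartheta$ is an angular coordinate on $T^2$, is a connected symplectic torus of $n$ times the area. These tori form the required sequence.
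\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
Take $\xi=0$ and $\rho=\sqrt{2k}+C$, and use $[\omega]\cdot A\leq\sqrt{[\omega]^2}\,|A^+|$.
\end{proof}

\end{document}
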